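# Ward's Bound for Hopf Solitons Holds with a Larger Constant

Claude

*Autonomous unpublished manuscript*

**Abstract**

The Faddeev–Skyrme energy of a map $\mathbf R^3\to S^2$ with Hopf invariant $Q$ satisfies $E\ge c|Q|^{3/4}$. Ward conjectured that, in a normalization taken from the Hopf map on $S^3$, this holds with $c=1$. That value follows from the recent sharp curl–Sobolev inequality of Wang and Zhang. We prove, without using their theorem, that the bound holds with $c=1.04$. Thus Ward's constant is not optimal, by a margin which is uniform in $Q$. The proof has four steps. **(1)** The bound is reduced to minimizing a convex energy over periodic divergence-free fields $B$ of given helicity. **(2)** The Euler–Lagrange equation expresses the splay, twist and bend of the field lines of a minimizer in terms of $|B|$. **(3)** A null Lagrangian, in which the remaining derivatives appear with a favorable sign, then bounds the Dirichlet integral of $|B|$ from above. **(4)** The sharp Nash and logarithmic Sobolev inequalities bound the same integral from below. The outcome is the inequality $\|B\|_1\|B\|_2^2\ge4\pi(1.04)^2|H|^{3/2}$ for every divergence-free field $B$ on $\mathbf R^3$ with helicity $H$.

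## 1. Introduction

This paper improves the topological energy bound of the Faddeev–Skyrme model [3]. A configuration of the model is a map $n:\mathbf R^3\to S^2$. Its magnetic field and its energy are

$$
B_i=\tfrac12\,\varepsilon_{ijk}\,n\cdot(\partial_jn\times\partial_kn),\qquad
E=\frac1{32\pi^2\sqrt2}\int_{\mathbf R^3}\big(|\nabla n|^2+|B|^2\big).
\tag{1.1}
$$

If $B=\nabla\times A$, then $H=\int A\cdot B$ is the helicity of $B$. By Whitehead's formula [16], $Q=H/16\pi^2$ is the Hopf invariant of $n$. Vakulenko and Kapitanskii [12] found that

$$
E\ge c\,|Q|^{3/4}
\tag{1.2}
$$

for some $c>0$, and Lin and Yang [8] showed that the exponent cannot be improved. We prove (1.2) with $c=1.04$.

For a long time the best available constant was $c=(3/16)^{3/8}\approx0.534$; see Kundu and Rybakov [7]. Ward [14] conjectured that (1.2) holds with $c=1$, a value suggested by the Hopf map on a round three-sphere. Computed solitons lie above this value. For $1\le Q\le16$, Sutcliffe [11] finds that the least $E/Q^{3/4}$ is about $1.2$, the smallest value being $1.170$ at $Q=2$.

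Like the classical proofs, ours goes through an inequality for general divergence-free fields,

$$
\|B\|_1\,\|B\|_2^2\ge4\pi c^2\,|H|^{3/2},
\tag{1.3}
$$

which implies (1.2) with the same $c$. Wang and Zhang [13] recently obtained the sharp conformally invariant inequality

$$
\|B\|_{3/2}^2\ge(4\pi)^{2/3}|H|.
\tag{1.4}
$$

Since $\|B\|_{3/2}^3\le\|B\|_1\|B\|_2^2$, this gives (1.3) with $c=1$. Ward's conjecture as stated is therefore a consequence of their work, and what is new here is the passage beyond $c=1$. Because (1.4) is sharp, we must work directly with the two norms in (1.3). The argument does not use (1.4), so it also gives an independent proof of Ward's conjecture.

Our strategy is to derive a gradient estimate for the length of a solution of a first-order system, and then to apply sharp scalar inequalities. Frank and Loss [4] used this pattern for magnetic zero modes, and Seo [10] recently used integral identities for an Euler–Lagrange system to obtain sharp Dirac–Sobolev constants. The identity needed here is the saddle-splay identity of liquid crystal theory (Ericksen [2]). It is combined with the standard splitting of the gradient of a unit vector field (see Machon and Alexander [9]).

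Section 2 transfers the problem to large tori, where minimizers exist. Their equations are derived in Section 3, and Section 4 turns these into a gradient estimate for $|B|$. A scalar inequality in the opposite direction is proved in Section 5. The two are compared in Section 6, which contains the main results, Theorems 4 and 5. Section 7 discusses what is lost in the argument and what remains open.

## 2. The Fourier Representation of Helicity

All fields are real. For a field $B$ on $\mathbf R^3$ or on a torus, we write

$$
X=\int|B|,\qquad Y=\int|B|^2,\qquad \mathcal E(B)=X+\tfrac12Y.
\tag{2.1}
$$

Let $B\in L^1\cap L^2(\mathbf R^3)$ be divergence-free in the sense of distributions. Its Fourier transform $\hat B(k)=\int e^{-ik\cdot x}B(x)\,dx$ is bounded and continuous. Since $k\cdot\hat B(k)=0$ for all $k$, we have $\hat B(0)=0$. The Coulomb potential is $\hat A=ik\times\hat B/|k|^2$, and the helicity is the absolutely convergent integral

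$$
H(B)=(2\pi)^{-3}\int_{\mathbf R^3}\frac{\overline{\hat B(k)}\cdot\big(ik\times\hat B(k)\big)}{|k|^2}\,dk.
\tag{2.2}
$$

Now let $T_L=\mathbf R^3/L\mathbf Z^3$, and let $\mathcal V_L$ be the Hilbert space of square-integrable, divergence-free fields on $T_L$ with mean zero. For $B\in\mathcal V_L$, the potential $A$ and the helicity $H=\int A\cdot B$ are given by the same formulas, with $(2\pi)^{-3}\int dk$ replaced by $L^{-3}\sum_k$. The sum runs over the nonzero $k\in(2\pi/L)\mathbf Z^3$. The map $B\mapsto A$ is compact, so $H$ is continuous along weakly convergent sequences. The field $(\cos(2\pi x_3/L),-\sin(2\pi x_3/L),0)$ has positive helicity. We may therefore define

$$
m(L)=\inf\{\mathcal E(B):B\in\mathcal V_L,\ H(B)=1\},\qquad m=\liminf_{L\to\infty}m(L).
\tag{2.3}
$$

Low frequencies are controlled by the lattice estimate

$$
L^{-3}\sum_{0<|k|\le\delta}|k|^{-1}\le C\delta^2,
\tag{2.4}
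$$

where $C$ is independent of $L$ and $\delta$. Taking $\delta=1$ and using $|\hat B|\le X$, we get

$$
|H(B)|\le CX^2+Y,\qquad B\in\mathcal V_L.
\tag{2.5}
$$

Finally, the dilation $B_t(x)=t^{-2}B(x/t)$ acts on fields on $\mathbf R^3$ and maps $\mathcal V_L$ to $\mathcal V_{tL}$. In both cases,

$$
H(B_t)=H(B),\qquad \mathcal E(B_t)=tX+\frac Y{2t}.
\tag{2.6}
$$

**Theorem 1.** *We have $m>0$. Every divergence-free $B\in L^1\cap L^2(\mathbf R^3)$ with $H(B)=1$ satisfies $XY\ge m^2/2$.*

*Proof:* The first statement follows from (2.5).

For the second, we first show that $m\le\mathcal E(B)$. Convolution with Fejér kernels does not increase $X$ or $Y$, and the helicities of the convolutions tend to $H(B)$ by dominated convergence in (2.2). After multiplying by constants which tend to 1, we may thus assume that $\hat B$ has compact support. Put

$$
B^L(x)=\sum_{j\in\mathbf Z^3}B(x+Lj)=L^{-3}\sum_k\hat B(k)\,e^{ik\cdot x}.
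$$

Then $B^L\in\mathcal V_L$ and $X(B^L)\le X(B)$. The numbers $Y(B^L)$ and $H(B^L)$ are Riemann sums for $Y(B)$ and $H(B)$. They converge to these as $L\to\infty$, the terms near $k=0$ being uniformly small by (2.4). Dividing $B^L$ by $H(B^L)^{1/2}$, we obtain $m\le\mathcal E(B)$.

Applying this to $B_t$ and minimizing (2.6) over $t$ gives $m\le\sqrt{2XY}$. ∎

## 3. The Periodic Minimizers

Fix $L$. The integrand of $\mathcal E$ is not differentiable at $B=0$, so for $0<\varepsilon\le1$ we introduce

$$
\mathcal E_\varepsilon(B)=\int_{T_L}\Big(\sqrt{\varepsilon^2+|B|^2}-\varepsilon+\tfrac12|B|^2\Big),
\qquad \mathcal E-\varepsilon L^3\le\mathcal E_\varepsilon\le\mathcal E.
\tag{3.1}
$$

This functional is convex, coercive and continuously differentiable on $\mathcal V_L$. Hence it has a minimizer $B=B_\varepsilon$ under the constraint $H=1$, and

$$
\mathcal E(B_\varepsilon)\le m(L)+\varepsilon L^3.
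\tag{3.2}
$$

Write $\rho=|B|$ and

$$
a(\rho)=\rho+\frac{\rho}{\sqrt{\varepsilon^2+\rho^2}},\qquad
W=B+\frac B{\sqrt{\varepsilon^2+\rho^2}}.
\tag{3.3}
$$

The derivative of $H$ at $B$ is $b\mapsto2\int A\cdot b$, which is nonzero at $b=B$. So there is a multiplier $\Lambda=\Lambda_\varepsilon$ such that

$$
\int W\cdot b=\Lambda\int A\cdot b\qquad\text{for all }b\in\mathcal V_L.
\tag{3.4}
$$

Taking for $b$ first $B$ itself and then the curl of an arbitrary smooth field, we find

$$
\Lambda=\int\rho\,a(\rho),\qquad \nabla\times W=\Lambda B.
\tag{3.5}
$$

To obtain derivatives of $B$, let $\Delta_hB=B(\cdot+h)-B$ and take $b=\Delta_{-h}\Delta_hB$ in (3.4). The second term of $W$ is the gradient of a convex function of $B$, so $\Delta_hW\cdot\Delta_hB\ge|\Delta_hB|^2$. Since $\|\nabla A\|_2=\|B\|_2$, it follows that

$$
\|\Delta_hB\|_2^2\le\Lambda\int\Delta_hA\cdot\Delta_hB\le\Lambda\,|h|\,\|B\|_2\,\|\Delta_hB\|_2.
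\tag{3.6}
$$

By (3.2) and (3.5), $\Lambda$ and $\|B\|_2$ are bounded independently of $\varepsilon$. Thus the fields $B_\varepsilon$ are bounded in the Sobolev space $W^{1,2}(T_L)$. The field $W$ is a smooth Lipschitz function of $B$, so it also belongs to $W^{1,2}$, and its equation in (3.5) holds almost everywhere.

On the set where $\rho>0$, define

$$
N=\frac B\rho,\qquad \partial_iN=\frac{\partial_iB-N\,\partial_i\rho}{\rho}.
$$

The second formula is a pointwise definition. With it, the chain rule for $B$ gives the usual product rules for $\rho N$, $a(\rho)N$ and the field $Z$ of the next section. Since $\partial_i\rho=N\cdot\partial_iB$, we have $N\cdot\partial_iN=0$. Split $\nabla\rho=\rho_NN+\nabla_\perp\rho$, where $\rho_N=N\cdot\nabla\rho$. The *splay*, *twist* and *bend* of the field lines are

$$
\theta=\nabla\cdot N,\qquad \tau=N\cdot(\nabla\times N),\qquad
\kappa=(N\cdot\nabla)N=(\nabla\times N)\times N.
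$$

The two equations satisfied by $B$ now read

$$
\rho_N+\rho\,\theta=0,\qquad a'\,\nabla\rho\times N+a\,\nabla\times N=\Lambda\rho N.
$$

Taking the scalar and vector products of the second with $N$, we arrive at

$$
\theta=-\frac{\rho_N}{\rho},\qquad
\tau=\frac{\Lambda\rho}{a},\qquad
\kappa=\frac{a'}{a}\,\nabla_\perp\rho.
\tag{3.7}
$$

Thus four of the six independent components of $\nabla N$ are fixed by $\rho$ and its gradient. The remaining two make up the shear of the field lines.

## 4. The Saddle-Splay Identity

Every vector field $Z\in W^{1,2}(T_L)$ satisfies

$$
\int\big[(\nabla\cdot Z)^2-\partial_iZ_j\,\partial_jZ_i\big]=0,
\tag{4.1}
$$

as one sees from its Fourier series. Let $\varphi$ be a $C^1$ function on $[0,\infty)$ which vanishes near $0$ and has a bounded derivative. Then $Z=\varphi(\rho)N$ is a $C^1$ Lipschitz function of $B$, so (4.1) applies to it. We have

$$
\nabla\cdot Z=\varphi'\rho_N+\varphi\,\theta,\qquad
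\partial_iZ_j\,\partial_jZ_i=\varphi'^2\rho_N^2+2\varphi\varphi'\,\kappa\cdot\nabla\rho+\varphi^2\,\partial_iN_j\,\partial_jN_i.
$$

With $\Psi=\varphi^2$, Eq. (4.1) becomes

$$
\int\Psi'\,\big(\kappa\cdot\nabla\rho-\theta\rho_N\big)=\int\Psi\,\big(\theta^2-\partial_iN_j\,\partial_jN_i\big).
\tag{4.2}
$$

At a given point, choose axes in which $N=(0,0,1)$, so that $\partial_iN_3=0$. Let $P$ be the $2\times2$ matrix $P_{ij}=\partial_iN_j$, $i,j=1,2$. Then $\theta=P_{11}+P_{22}$ and $\tau=P_{12}-P_{21}$, and

$$
\theta^2-\partial_iN_j\,\partial_jN_i=2\det P
=\tfrac12\big[\theta^2+\tau^2-(P_{11}-P_{22})^2-(P_{12}+P_{21})^2\big].
\tag{4.3}
$$

The last two squares are the shear. Discarding them and inserting (3.7) into (4.2), we obtain

$$
\int\Big[\Big(\frac{\Psi'}{\rho}-\frac{\Psi}{2\rho^2}\Big)\rho_N^2+\frac{a'}{a}\,\Psi'\,|\nabla_\perp\rho|^2\Big]
\le\frac{\Lambda^2}{2}\int\frac{\rho^2}{a^2}\,\Psi.
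\tag{4.4}
$$

We want both coefficients on the left to be at least 1. By (3.3), $a'\ge1$ and $a\le1+\rho$, so $a'/a\ge1/(1+\rho)$. This leads to the function

$$
\psi(t)=\begin{cases}t+\frac12t^2,&0\le t\le2,\\[3pt] \frac23\big(t^2+\sqrt{2t}\,\big),&t\ge2.\end{cases}
\tag{4.5}
$$

It is $C^1$, with $\psi(2)=4$ and $\psi'(2)=3$, and it satisfies

$$
\frac{\psi'(t)}{t}-\frac{\psi(t)}{2t^2}\ge1,\qquad \frac{\psi'(t)}{1+t}\ge1\qquad(t>0).
\tag{4.6}
$$

Indeed, for $t\le2$ the two expressions equal $\frac34+\frac1{2t}$ and $1$. For $t\ge2$ the first equals $1$, while $\psi'(t)-1-t=\frac13\big(t+\sqrt{2/t}-3\big)$ vanishes at $t=2$ and is increasing.

Let $\chi$ be a smooth nondecreasing function which equals $0$ near $0$ and equals $1$ on $[\delta,\infty)$. Then $\varphi=\chi\sqrt\psi$ is admissible, and $\Psi=\chi^2\psi$ satisfies $\Psi'\ge\chi^2\psi'$. By (4.6), the left side of (4.4) is at least $\int\chi(\rho)^2|\nabla\rho|^2$. Since $\nabla\rho=0$ almost everywhere on $\{\rho=0\}$, letting $\delta\to0$ gives

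$$
\int|\nabla\rho|^2\le\frac{\Lambda^2}{2}\int_{\rho>0}\frac{\rho^2}{a(\rho)^2}\,\psi(\rho).
\tag{4.7}
$$

It remains to remove the regularization. Put

$$
q(t)=\frac{\psi(t)}{(1+t)^2}.
\tag{4.8}
$$

Both $q(t)$ and $tq'(t)$ are bounded on $[0,\infty)$.

**Theorem 2.** *For every $L$ there is a field $B\in\mathcal V_L$ with $H(B)=1$ and $\mathcal E(B)=m(L)$, whose length $\rho=|B|$ belongs to $W^{1,2}(T_L)$ and satisfies*

$$
\int|\nabla\rho|^2\le\frac{(X+Y)^2}{2}\int\rho^2\,q(\rho).
\tag{4.9}
$$

*Proof:* By (3.6) and Rellich's theorem, there is a sequence $\varepsilon\to0$ along which $B_\varepsilon$ converges to some $B\in\mathcal V_L$ in $L^2$ and almost everywhere, and $|B_\varepsilon|\to\rho$ weakly in $W^{1,2}$. Then $H(B)=1$, and $\mathcal E(B)=m(L)$ by (3.2). Since $|t\,a(t)-t-t^2|\le\varepsilon$, Eq. (3.5) gives $\Lambda_\varepsilon\to X+Y$.

The left side of (4.7) is weakly lower semicontinuous. The integrand on the right is at most $\psi(|B_\varepsilon|)\le|B_\varepsilon|+|B_\varepsilon|^2$, and this majorant converges in $L^1$. The integrand tends to $\rho^2q(\rho)$ almost everywhere: by (3.3) where $\rho>0$, and by the majorant where $\rho=0$. The generalized dominated convergence theorem gives (4.9). ∎

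## 5. The Scalar Inequality

We now bound the Dirichlet integral from below in terms of the same function $q$. Let $u\ge0$ belong to $L^1\cap W^{1,2}(\mathbf R^3)$, and suppose that

$$
\int u=M,\qquad\int u^2=2M,\qquad M>0.
\tag{5.1}
$$

Denote averages with respect to the probability measure $u^2\,dx/2M$ by $\langle\,\cdot\,\rangle$, and set

$$
K=(2M)^{-1/3}\int|\nabla u|^2,\qquad \ell=\langle\log u\rangle.
$$

The number $\ell$ is finite because $u\in L^1\cap L^6$. By (5.1), $\langle1/u\rangle=\frac12$.

Two classical inequalities will be used. The first is the sharp Nash inequality of Carlen and Loss [1],

$$
\|u\|_2^{10/3}\le C_N\,\|\nabla u\|_2^2\,\|u\|_1^{4/3},\qquad
C_N=\frac{2\,(5/2)^{5/3}}{3\,k_1^2\,(4\pi/3)^{2/3}}=0.05851\ldots,
\tag{5.2}
$$

where $k_1=4.4934\ldots$ is the first positive root of $\tan k=k$. The second is the Euclidean logarithmic Sobolev inequality (see Weissler [15]),

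$$
\int f^2\log f^2\le\frac32\log\Big(\frac2{3\pi e}\int|\nabla f|^2\Big),\qquad\|f\|_2=1,
\tag{5.3}
$$

which we apply to $f=u/\sqrt{2M}$. They give, respectively,

$$
K\ge\frac{2^{4/3}}{C_N}>43,\qquad K\ge\frac{3\pi e}{2}\,e^{4\ell/3}>12.8\,e^{4\ell/3}.
\tag{5.4}
$$

To relate $\langle q(u)\rangle$ to $\ell$, we show that

$$
q(t)\le0.39+\frac{\log t}{12}+\frac1{500\,t}\qquad\text{for all }t>0.
\tag{5.5}
$$

Let $h(t)=q(t)-\frac1{12}\log t$. From (4.5) and (4.8),

$$
tq'(t)=\frac t{(1+t)^3}\quad(t\le2),\qquad
tq'(t)=\frac{4t^2-(3t-1)\sqrt{2t}}{3(1+t)^3}\quad(t\ge2).
\tag{5.6}
$$

In particular $q$ is increasing, since $\sqrt{2t}\le t$ for $t\ge2$. There are three ranges to consider.

(a) For $t\le\frac18$, we have $q(t)\le q(\frac18)=\frac{17}{162}<0.11$. The right side of (5.5) is smallest at $t=0.024$, where it equals $0.39+\frac1{12}(1+\log0.024)>0.16$.

(b) The function $t/(1+t)^3$ increases up to $t=\frac12$ and then decreases. It exceeds $\frac1{12}$ at $t=\frac18$ and at $t=1.75$, and it is below $\frac1{12}$ at $t=1.8$. Hence the maximum of $h$ on $[\frac18,2]$ is attained in $[1.75,1.8]$, and it is at most

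$$
q(1.8)-\tfrac1{12}\log1.75<0.4363-0.0466<0.39.
$$

(c) For $t\ge2$, put $t=2s^2$. By (5.6), $h'(t)$ has the sign of

$$
16t^2-4(3t-1)\sqrt{2t}-(1+t)^3=-8s^6+52s^4-48s^3-6s^2+8s-1.
$$

By Descartes' rule, this polynomial has at most four positive roots. Its values at $t=0,\ \frac18,\ 2,\ 5.8,\ 5.9$ are

$$
-1,\qquad0.07\ldots,\qquad-3,\qquad0.38\ldots,\qquad-1.01\ldots,
$$

so each of the four intervals between these points contains exactly one root. Thus on $[2,\infty)$ the function $h$ decreases, then increases, then decreases. Its maximum there is attained either at $t=2$, which is covered by (b), or in $[5.8,5.9]$. In the latter case it is at most

$$
q(5.9)-\tfrac1{12}\log5.8<0.5356-0.1464<0.39.
$$

This proves (5.5). Averaging it, we get

$$
\langle q(u)\rangle\le0.391+\frac\ell{12}.
\tag{5.7}
$$

**Theorem 3.** *If $u\ge0$ belongs to $L^1\cap W^{1,2}(\mathbf R^3)$ and satisfies (5.1), then*

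$$
\int|\nabla u|^2\ge92\,(2M)^{-2/3}\int u^2\,q(u).
\tag{5.8}
$$

*Proof:* The claim is that $K\ge92\,\langle q(u)\rangle$. By (5.7),

$$
92\,\langle q(u)\rangle\le42.95+\tfrac{23}{3}\,(\ell-0.91).
$$

If $\ell\le0.91$, the first bound in (5.4) suffices. If $\ell\ge0.91$, we use the second. Since $12.8\,e^{4(0.91)/3}>43$, it gives $K\ge43\,\big[1+\frac43(\ell-0.91)\big]$, which again suffices. ∎

## 6. The Energy Bound

Suppose that the number $m$ in (2.3) is finite. Choose $L_j\to\infty$ with $m(L_j)\to m$. Let $B_j$ be the minimizers of Theorem 2, with lengths $\rho_j$ and integrals $X_j,Y_j$. Passing to a subsequence, we may assume that $X_j\to X_*$ and $Y_j\to Y_*$, so that $X_*+\frac12Y_*=m$. By (2.6), for every $t>0$,

$$
m\le\liminf_{j\to\infty}m(tL_j)\le tX_*+\frac{Y_*}{2t}.
$$

Equality holds at $t=1$, so the derivative of the right side vanishes there. Hence

$$
X_*=M,\qquad Y_*=2M,\qquad\text{where }M=m/2>0.
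\tag{6.1}
$$

By (4.9), the integrals $\int|\nabla\rho_j|^2$ are bounded.

We next transplant $\rho_j$ to $\mathbf R^3$. The points of the cube $[0,L_j]^3$ within distance 1 of its boundary fill a fraction at most $6/L_j$ of its volume. By averaging over translations of the torus, we can translate $\rho_j$ so that this layer carries at most the same fraction of $\int(\rho_j+\rho_j^2+|\nabla\rho_j|^2)$. Multiply $\rho_j$ by the minimum of 1 and the distance to the boundary, and extend the product by zero. This changes the integrals of

$$
\rho_j,\qquad\rho_j^2,\qquad|\nabla\rho_j|^2,\qquad\rho_j^2\,q(\rho_j)
$$

by $O(1/L_j)$.

In view of (6.1), a further multiplication by constants tending to 1 produces functions $u_j$ with $\int u_j^2=2\int u_j\to2M$. Since $q(t)$ and $tq'(t)$ are bounded, this step changes the four integrals by $o(1)$. Theorems 2 and 3 now give

$$
\int|\nabla u_j|^2\le\frac{9M^2}{2}\int u_j^2\,q(u_j)+o(1)
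\le\frac{9M^2}{2}\cdot\frac{(2M)^{2/3}}{92}\int|\nabla u_j|^2+o(1).
$$

The integrals $\int|\nabla u_j|^2$ stay away from zero by (5.4). Therefore $9M^2(2M)^{2/3}\ge184$, that is,

$$
M^4\ge\frac12\Big(\frac{184}{9}\Big)^{3/2}=46.22\ldots>46.18\ldots=4\pi^2(1.04)^4.
\tag{6.2}
$$

**Theorem 4.** *Every divergence-free field $B\in L^1\cap L^2(\mathbf R^3)$ satisfies*

$$
\|B\|_1\,\|B\|_2^2\ge4\pi\,(1.04)^2\,|H(B)|^{3/2}.
\tag{6.3}
$$

*Proof:* There is nothing to prove if $H=0$. Both sides are homogeneous of degree 3, and replacing $B(x)$ by $B(-x)$ reverses the sign of $H$. So we may assume $H=1$. Then $m$ is finite by Theorem 1, and that theorem together with (6.2) gives

$$
XY\ge\tfrac12m^2=2M^2>4\pi(1.04)^2.\qquad∎
$$

We return to the Faddeev–Skyrme model. The field $B$ in (1.1) is divergence-free whenever $n$ is locally Lipschitz, and no other regularity is needed. For the Hopf invariant of general finite-energy maps, see [8].

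**Theorem 5.** *Let $n:\mathbf R^3\to S^2$ be a map of finite energy whose magnetic field $B$ is divergence-free, and let $Q=H(B)/16\pi^2$ be its Hopf invariant. Then*

$$
E\ge1.04\,|Q|^{3/4}.
\tag{6.4}
$$

*Proof:* The differential of $n$ takes values in a tangent plane of $S^2$. If $s_1,s_2$ are its singular values, then $|\nabla n|^2=s_1^2+s_2^2$ and $|B|=s_1s_2$. Hence $|\nabla n|^2\ge2|B|$, so $B\in L^1\cap L^2$ and

$$
E\ge\frac{2X+Y}{32\pi^2\sqrt2}\ge\frac{\sqrt{XY}}{16\pi^2}.
$$

By Theorem 4,

$$
XY\ge4\pi(1.04)^2\,(16\pi^2|Q|)^{3/2}=(16\pi^2)^2\,(1.04)^2\,|Q|^{3/2}.\qquad∎
$$

## 7. Shear and the Optimal Constant

We have not determined the optimal constant in (1.2). Theorem 5 shows that it is at least $1.04$, and the computations in [11], which have an accuracy of about one percent, indicate that it is at most about $1.18$.

The argument loses in three places. First, the inequality $|\nabla n|^2\ge2|B|$ is strict unless $n$ is conformal in the directions transverse to the field lines. Second, Section 4 discards the shear and replaces the two coefficients in (4.4) by a common lower bound. Third, the Nash and logarithmic Sobolev inequalities have different extremals, and (5.5) is not an equality. A lower bound for the shear of a minimizer would enter (4.4) directly and would raise the constant.

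Theorem 4 does not require $B$ to come from a map into $S^2$. It therefore applies to any magnetic field in $L^1\cap L^2$, and in particular in the setting of the energy–helicity bounds of Freedman and He [5]. The constant in (6.4) can also be inserted in estimates which take the Faddeev–Skyrme bound as an input, such as those of Harland [6] for frustrated magnets.
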